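\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Fil}{\mathrm{Fil}}

\title{Ceresa cycles of abelian covers of the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the abelian covers of the projective line, branched at three points, whose Ceresa cycle is torsion modulo algebraic equivalence: besides the hyperelliptic ones there are exactly three. We also show that, for any separable polynomial $f$ of degree at least 3, the Ceresa cycle of $y^n=f(x)$ has infinite order modulo algebraic equivalence for all large $n$. The method is to compare a double iterated integral with its pull-back by Frobenius and to find a denominator that cannot cancel. The two results are Theorems \ref{main} and \ref{super}.
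\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective complex curve of genus at least 3, embedded in its jacobian by means of a divisor $b$ of degree one. Its Ceresa cycle is
$$
Z_b:=[X]-[-1]_*[X].
$$
This cycle is homologically trivial, and its class modulo algebraic equivalence does not depend on $b$. The class vanishes for hyperelliptic curves and has infinite order for a very general curve \cite{Ce}.

The first explicit examples came from Fermat curves and their quotients, that is, from the abelian covers of $\mathbb{P}^1$ branched at three points. Harris \cite{Har} showed that the class of the Fermat quartic is non-zero, and Bloch \cite{Bl} that it has infinite order. Quotients of small degree were studied by Kimura \cite{Ki}. Otsubo \cite{Ot} and Tadokoro \cite{Ta} proved non-vanishing in many degrees by a numerical method, which cannot certify infinite order. Modulo \emph{rational} equivalence, infinite order was proved by Eskandari and Murty \cite{EM} for Fermat curves whose degree has a prime factor greater than 7, and by Nemoto \cite{Ne} for certain quotients. In the other direction, the class is torsion for the three non-hyperelliptic Fermat quotients
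\begin{equation}\label{three}
y^3=x^4+x,\qquad y^3=x^4+1,\qquad y^3=x^5+1,
\end{equation}
by \cite{BS}, \cite{LiS} and \cite{LaS}. Lilienfeldt and Shnidman \cite{LiS} tested a sufficient condition for torsion on the cyclic quotients of degree at most 50 and found no other example. Whether there are others was left open. We prove that the list (\ref{three}) is complete. We also treat cyclic covers $y^n=f(x)$ with any number of branch points, in any position, whose jacobians need not have complex multiplication.

The Ceresa cycle controls the double iterated integrals on $X$. If it is torsion, then certain double integrals of holomorphic forms must agree with the Frobenius pull-backs of others, up to terms with $p$-integral coefficients. On an abelian cover the exponents of the forms can be chosen so that this fails, for a reason which is visible in a leading coefficient or in a residue modulo $p$.

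In \S 2 we make this comparison precise. Proposition \ref{frob} rests on the theorem of Hain and Matsumoto \cite{HM} and on the crystalline comparison theorem for fundamental groups. Algebraic equivalence enters through forms of type $(3,0)$, as in \cite{Har} and \cite{Bl}. The outcome is the system (\ref{gauge}). The technique of expressing Frobenius by such a system, and of examining the Taylor coefficients of its solution for the lifting $z\mapsto z^p$, is that of Deligne \cite{De} and \"Unver \cite{Un} on the thrice punctured line.

In \S 3 we reduce (\ref{gauge}) modulo $p$ for the curves $y^n=f(x)$ and prove Theorem \ref{super}. The lower bound on $n$ is explicit, but it depends on $f$. In \S 4 we turn to three branch points, and obtain in Proposition \ref{criterion} a criterion for infinite order in terms of $3\times 3$ magic squares. In \S 5 we construct these squares, by a lattice point argument for large covers and by a table for the rest. The classification is Theorem \ref{main}.

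\section{Double integrals}

We say that a curve is \emph{Ceresa torsion} if its Ceresa cycle is torsion modulo algebraic equivalence. This property is unaffected by extension of the base field and is preserved by specialization \cite[\S 2.2]{LaS}. By push-forward, it passes from a curve to any curve that it dominates.

Let $X$ be a smooth projective curve of genus at least 3 over a number field $k$, and let $b\in X(k)$. Let $\Gamma$ be a finite abelian group of automorphisms of $X$, whose characters take values in $k$, such that the divisor class $\tau b-b$ is torsion for every $\tau\in\Gamma$. Fix an odd prime $p\nmid|\Gamma|$ and an embedding of $k$ in a finite unramified extension $K$ of $\Q_p$, with ring of integers $W$. We assume that $X$ has a smooth proper model over $W$, which we also denote by $X$.

The module $H:=H^1_{dR}(X/W)$ carries the semilinear crystalline Frobenius $\phi$, which raises the characters of $\Gamma$ to the $p$-th power. Recall from \cite{Ma} that
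\begin{equation}\label{mazur}
pH\subseteq\phi H,\qquad \phi^{-1}(pH)=\Fil^1H+pH .
\end{equation}
A connection is \emph{unipotent} if it is an iterated extension of trivial ones. Such a connection on $X$ is a crystal, so it has a Frobenius pull-back $F^*$. For holomorphic forms $\omega_1,\omega_2,\kappa$, let $\cE(\omega_1,\omega_2;\kappa)$ be the trivial bundle with basis $\epsilon_0,\epsilon_1,\epsilon_2$ and connection
$$
\nabla\epsilon_0=0,\qquad \nabla\epsilon_1=\omega_1\epsilon_0,\qquad \nabla\epsilon_2=\omega_2\epsilon_1+\kappa\epsilon_0 .
$$

Let $\mathfrak{u}$ be the Lie algebra of the largest two-step nilpotent quotient of the unipotent fundamental group of $(X,b)$. In both the $p$-adic \'etale and the de Rham realization there is an exact sequence
$$
0\to H^1\to\mathfrak{u}^\vee\to R\to0,\qquad R:=\ker(\Lambda^2H^1\to H^2).
$$
Tensoring with $H^1$ and pushing out by the cup product gives an extension
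\begin{equation}\label{ext}
0\to H^2\to E\to R\otimes H^1\to 0 .
\end{equation}
We will use three known facts.

(i) View the $p$-adic \'etale Abel--Jacobi class $\nu$ of $Z_b$ as an extension of $\Lambda^3H^1$ by $H^2=\Q_p(-1)$. Up to a non-zero rational factor, the class of (\ref{ext}) as an extension of $\mathrm{Gal}(\overline{k}/k)$-modules is the pull-back of $\nu$ by the wedge product $R\otimes H^1\to\Lambda^3H^1$. This is \cite[Theorem 3]{HM}; see also \cite[\S 6.2]{DL}.

(ii) The \'etale realization of $\mathfrak{u}$ is crystalline over $K$, and $D_{cris}$ takes it to the de Rham realization, with its Frobenius and Hodge filtration \cite{Ol}, \cite{AIK}. A unipotent connection of rank 3 on $X_K$ with a basis of its fiber at $b$ is the same as a nilpotent matrix representation of $\mathfrak{u}_{dR}$, and $F^*$ acts by applying $\phi$ to the matrix entries.

(iii) The matrix attached to $\cE(\omega_1,\omega_2;\kappa)$ has the entries $\omega_1,\omega_2$ above the diagonal and $\ell(\omega_1,\omega_2)+\kappa$ in the corner. Here $\ell(\omega_1,\omega_2)\in\mathfrak{u}_{dR}^\vee$ lifts $\omega_1\wedge\omega_2$. It is the iterated integral $\pm\frac12\int(\omega_1\omega_2-\omega_2\omega_1)$, so it lies in $\Fil^2$ \cite{Ha}.

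\begin{proposition}\label{frob}
Suppose that $X$ is Ceresa torsion. Let $r\geq1$, and let $\omega_1,\omega_2$ be holomorphic eigenforms for $\Gamma$ such that the classes $\phi^r\omega_1$ and $\phi^r\omega_2$ are holomorphic. Then there is an isomorphism
$$
F^{r*}\cE(\omega_1,\omega_2;0)\simeq\cE(\phi^r\omega_1,\phi^r\omega_2;\kappa)
$$
over $X_K$ which matches the bases at $b$. Here $\kappa$ is a holomorphic form on which $\Gamma$ acts as it does on $\phi^r\omega_1\otimes\phi^r\omega_2$.
\end{proposition}

\begin{proof}
Put $\kappa:=\phi^r\ell(\omega_1,\omega_2)-\ell(\phi^r\omega_1,\phi^r\omega_2)\in H_K$. By (ii) and (iii), we only need to show that $\kappa$ is holomorphic and has the stated character.

Call a Galois stable subspace $N\subseteq\Lambda^3H^1$ \emph{null} if $\nu$ splits over it. We claim that for such an $N$ and for $\xi\in H_K$,
\begin{equation}\label{null}
\phi^r\omega_1\wedge\phi^r\omega_2\wedge\xi\in D_{cris}(N)\quad\text{implies}\quad\kappa\cup\xi=0 .
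\end{equation}
By (i), the extension (\ref{ext}) splits over the inverse image $N'$ of $N$. By (ii), we get a section $s:D_{cris}(N')\to E_{dR}$ which commutes with $\phi$ and respects the filtrations. Since $\Fil^2H^2=0$, an element of $\Fil^2D_{cris}(N')$ has only one lifting to $\Fil^2E_{dR}$. Therefore the images in $E_{dR}$ of
$$
\ell(\omega_1,\omega_2)\otimes\phi^{-r}\xi\qquad\text{and}\qquad\ell(\phi^r\omega_1,\phi^r\omega_2)\otimes\xi
$$
are both values of $s$. So $\phi^r$ takes the first to the second, and this is (\ref{null}).

A non-zero multiple of $Z_b$ is the image of a homologically trivial divisor on a smooth projective curve $Y$ under a correspondence $\Xi$. If we allow $Y$ to be geometrically disconnected, we can take all of these over $k$. The same multiple of $\nu$ is then pulled back by $\Xi^*:\Lambda^3H^1\to H^1(Y)(-1)$, so $N:=\ker\Xi^*$ is null. The target of $\Xi^*$ has $\Fil^3=0$, so $D_{cris}(N)$ contains $\Fil^3\Lambda^3H_K$. By (\ref{null}), $\kappa$ is orthogonal to all holomorphic forms, and hence is holomorphic.

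Translation by a torsion point acts trivially on the Chow groups of an abelian variety with rational coefficients. Hence $\tau_*Z_b=Z_{\tau b}$ equals $Z_b$ up to torsion, and $\nu$ is $\Gamma$-invariant. So the sum of the non-trivial isotypic components of $\Lambda^3H^1$ is null as well. Applying (\ref{null}) to it gives the character of $\kappa$.
\end{proof}

By a \emph{lattice} in a connection on $X_K$ we mean a unipotent connection on $X$ with that generic fiber.

\begin{lemma}\label{integral}
In Proposition \ref{frob}, let $\cL$ be a lattice in the left hand side whose fiber at $b$ has a basis of the form $p^{-a_i}F^{r*}\epsilon_i$, $0\le i\le 2$. Put $\eta_i:=p^{a_{i-1}-a_i}\phi^r\omega_i$. Then $\cL\simeq\cE(\eta_1,\eta_2;p^{a_0-a_2}\kappa)$ over $W$, compatibly with the bases at $b$. In particular, these three forms are integral.
\end{lemma}

\begin{proof}
After rescaling the bases we have such an isomorphism over $K$. It is a section over $X_K$ of an iterated extension of trivial bundles on $X$, and it is integral at $b$. If it were not integral, then its product with some positive power of $p$ would reduce to a non-zero section vanishing at $b$. But on a connected proper curve a non-zero section of such a bundle vanishes nowhere. The same applies to the inverse.
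\end{proof}

\begin{lemma}\label{divided}
Let $\omega_1,\omega_2\in\Fil^1H$. For a local lifting $\psi$ of the absolute Frobenius to the formal completion of $X$, put $\tilde\epsilon_i:=p^{-i}\psi^*\epsilon_i$. These local bases span a lattice in $F^*\cE(\omega_1,\omega_2;0)[1/p]$. If $\psi$ is replaced by $\psi'$, then $\tilde\epsilon_i$ changes by $t_i\tilde\epsilon_{i-1}$ plus lower terms, where, for a local coordinate $z$,
\begin{equation}\label{change}
t_i\equiv\frac{\psi'^*z-\psi^*z}{p}\,\Big(\frac{\omega_i}{dz}\Big)^p\pmod p .
\end{equation}
\end{lemma}

\begin{proof}
The connection forms in this basis are $p^{-1}\psi^*\omega_i$, which are integral. The gluing takes $\psi'^*\epsilon$ to $\sum_{n\ge0}\frac{1}{n!}(\psi'^*z-\psi^*z)^n\,\psi^*(\nabla_{d/dz}^n\epsilon)$. The term $n=1$ is divisible by $p$ and lowers the index by one. Since $p$ is odd, the terms with $n\geq2$ are divisible by $p^2$.
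\end{proof}

\begin{corollary}\label{cor}
Suppose that $X$ is Ceresa torsion, and let $\omega_1,\omega_2\in\Fil^1H$ be eigenforms such that the classes $\eta_i:=\phi\omega_i/p$ are holomorphic. Then there is a $\kappa\in\Fil^1H$, with the character of $\eta_1\otimes\eta_2$, and for each local lifting $\psi$ there are integral functions $g_1,g_2,h$, such that
\begin{equation}\label{gauge}
dg_i=\frac{\psi^*\omega_i}{p}-\eta_i,\qquad dh=g_1\frac{\psi^*\omega_2}{p}-g_2\eta_1-\kappa .
\end{equation}
A change of lifting adds $t_i$ to $g_i$. If $\psi$ fixes $b$, then $g_1,g_2,h$ vanish at $b$. If $\Gamma$ fixes $b$ and commutes with $\psi$, then $g_i$ has the character of $\eta_i$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{integral} to the lattice of Lemma \ref{divided}. The isomorphism has the form $\tilde\epsilon_0\mapsto\epsilon_0$, $\tilde\epsilon_1\mapsto\epsilon_1+g_1\epsilon_0$, $\tilde\epsilon_2\mapsto\epsilon_2+g_2\epsilon_1+h\epsilon_0$, and (\ref{gauge}) says that it is horizontal. The last statement holds because the isomorphism is determined by its value at $b$.
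\end{proof}

\section{Superelliptic curves}

\begin{proposition}\label{superprop}
Let $f$ be a monic polynomial of degree $d\geq3$ over a number field. Suppose that at some unramified prime above $p>d+1$ the coefficients of $f$ are integral and its discriminant is a unit. If $n>2pd$ and $p\nmid n$, then the curve $y^n=f(x)$ is not Ceresa torsion.
\end{proposition}

\begin{proof}
After adjoining $\mu_n$ and the roots $x_1,\dots,x_d$ of $f$, we are in the setting of \S 2, with $\Gamma=\mu_n$ and the fixed point $b=(x_1,0)$. For $0<e<n$, let $H_e\subseteq H$ be the eigenspace with the character of $y^e$. Its holomorphic elements are the forms $y^eQ(x)\,dx/f$ with $\deg Q<d-1-de/n$. If $e<n/d$, then $H_{n-e}$ contains no holomorphic form, so $H_e$ consists of holomorphic forms, namely those with $\deg Q\leq d-2$.

Let $e_1,e_2$ be the largest integers less than $n/d$ with $e_1\equiv0$ and $e_2\equiv-n$ modulo $p$. Write $e_1=pe_1'$ and $e_2+n=pe_2'$. The hypotheses give $0<e_i'<n/d$ and $n/d<e_1+e_2<n$. Take $\rho=Q\,dx/f$ with $Q\in W[x]$ and $\deg Q\le d-2$, and put $\omega_i:=y^{e_i'}\rho$.

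Suppose that the curve is Ceresa torsion. Since $\phi H_{e_i'}\subseteq H_{e_i}$, Corollary \ref{cor} applies, and
$$
\eta_i=y^{e_i}Q_i\frac{dx}{f},\qquad \kappa=y^{e_1+e_2}Q_3\frac{dx}{f},
$$
where $Q_1,Q_2$ have degree at most $d-2$ and $Q_3$ has degree at most $d-3$. By (\ref{mazur}), the map $\phi/p:H_{e_1'}\to H_{e_1}$ is bijective. So we may prescribe $Q_1$ arbitrarily.

From now on we work modulo $p$. As $p\nmid n$, liftings $\psi$ which commute with $\Gamma$ exist on all $\Gamma$-stable affine open sets. For such a lifting, $u_i:=g_i/y^{pe_i'}$ is a rational function of $x$. By (\ref{gauge}),
$$
du_i=\tilde\rho-\rho_i,\qquad\text{where}\quad\tilde\rho:=\frac{\psi^*\rho}{p},\quad\rho_1:=Q_1\frac{dx}{f},\quad\rho_2:=Q_2\frac{dx}{f^2}.
$$
By (\ref{change}), a change of lifting adds the same function to $u_1$ and to $u_2$. So $L:=u_1-u_2$ does not depend on $\psi$, and we can compute it near each point with a lifting which is defined there. Since the $g_i$ are regular and $e_i<n$, we find that $L$ vanishes at $\infty$ and has at most simple poles, all of them among the $x_j$. Moreover $dL=\rho_2-\rho_1$.

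Divide the last equation in (\ref{gauge}) by $y^{pe_1'+pe_2'}$. It shows that $Q_3\,dx/f^2$ differs by an exact form from
$$
u_1\tilde\rho-u_2\rho_1=u_1\,du_1+L\rho_1 .
$$
Hence $\theta:=L\rho_1-Q_3\,dx/f^2$ has no residues. Let $P$ be a polynomial of degree $d+1$ with $P'=f$. At $x_j$ the form $\theta$ has at most a double pole and $P-P(x_j)$ has a double zero. So $P\theta$ has no residue at any $x_j$, and therefore none at $\infty$. Now $PQ_3\,dx/f^2$ and $PL\rho_2$ are regular at $\infty$. Substituting $\rho_1=\rho_2-dL$ and integrating by parts, we obtain
\begin{equation}\label{res}
\mathrm{Res}_\infty(fL^2\,dx)=0 .
\end{equation}

Write $L=\sum_{i\geq1}l_ix^{-i}$ and $Q_1/f=\sum_{i\geq2}q_ix^{-i}$. From $dL=\rho_2-\rho_1$ we get $il_i=q_{i+1}$ for $i\leq d$. Since $q_2,\dots,q_d$ can be prescribed, so can $l_1,\dots,l_{d-1}$. Take $l_1=0$. Then the coefficient of $x^{-1}$ in $fL^2$ is a quadratic form in $l_2,\dots,l_{d-1}$, in which $l_2l_{d-1}$ has coefficient 1 or 2. This form takes a non-zero value, contrary to (\ref{res}).
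\end{proof}

\begin{theorem}\label{super}
Let $f\in\C[x]$ be separable of degree $d\geq3$. For all sufficiently large $n$, the Ceresa cycle of $y^n=f(x)$ has infinite order modulo algebraic equivalence.
\end{theorem}

\begin{proof}
By scaling and specializing, we may assume that $f$ is monic with algebraic coefficients. Choose two different primes $p,p'$ as in Proposition \ref{superprop}, and let $n>4pp'd^2$. Then either the part of $n$ prime to $p$ exceeds $2pd$, or its $p$-part exceeds $2p'd$. In both cases the curve dominates one to which the proposition applies.
\end{proof}

\section{Fermat quotients}

Let $T:=\{(\alpha,\beta,\gamma)\in(\Q/\Z)^3\mid\alpha+\beta+\gamma=0\}$. For a finite subgroup $G\subset T$ of exponent $m$, let $C_G$ be the curve over $\Q(\mu_m)$ whose function field is generated by $x$ and the functions $x^\alpha(1-x)^\beta$, for $(\alpha,\beta,\gamma)\in G$. Over $\C$ these are all the abelian covers of $\mathbb{P}^1$ unramified outside $0,1,\infty$. Permuting the three coordinates does not change the complex curve, and subgroups of $G$ give quotients of $C_G$.

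The curve $C_G$ is a quotient of the Fermat curve $u^m+v^m=1$. We take for $\Gamma$ the Galois group of the cover, whose character group is $G$, and for $b$ the image of $(0,1)$. For $\zeta\in\mu_m$, the line $v=\zeta$ meets the Fermat curve only at $(0,\zeta)$, so the classes $\tau b-b$ are torsion. Thus \S 2 applies for every odd $p\nmid m$, if the genus is at least 3.

The eigenspace $H_\chi$ is zero if a coordinate of $\chi\in G$ vanishes, and has rank one otherwise. In the latter case we represent $\chi$ by $(\alpha,\beta,\gamma)\in(0,1)^3$, and call $\chi$ \emph{holomorphic} if $\alpha+\beta+\gamma=1$. Exactly one of $\pm\chi$ is holomorphic. If $\chi$ is, then $H_\chi$ is generated by the holomorphic form
$$
\omega_\chi:=x^{\alpha-1}(1-x)^{\beta-1}dx .
$$
Otherwise $H_\chi\simeq H^1(\cO)_\chi$. By (\ref{mazur}), $\phi H_\chi=pH_{p\chi}$ in the first case and $\phi H_\chi=H_{p\chi}$ in the second.

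A \emph{square} for $G$ is a $3\times3$ matrix $M$ of positive rational numbers, with all row and column sums equal to 1, whose rows represent elements $\chi_1,\chi_2,\chi_3$ of $G$. Let $p$ be an odd prime which does not divide the denominators of $M$. Let $D$ be the matrix with entries in $\{0,\dots,p-1\}$ such that $D\equiv-M\pmod p$. Every row and column of $D$ has sum $p-1$ or $2p-1$, and we call a row \emph{low} or \emph{high} accordingly. The rows of $(M+D)/p$ represent $\chi_i':=p^{-1}\chi_i$. So the $i$-th row is low exactly when $\chi_i'$ is holomorphic.

\begin{definition}\label{good}
The square $M$ is \emph{good} at $p$ if either

(a) $D$ has two low rows whose entries in some column add up to $p$; or

(b) all rows of $D$ are high, and the coefficient of $\prod x_{ij}^{p-1-D_{ij}}$ in $\det(x_{ij})^{p-2}$ is prime to $p$.
\end{definition}

\begin{remark}\label{entry}
The coefficient in (b) is, up to normalization, a $3j$ symbol in the form given by Regge \cite{Re}. It is prime to $p$ whenever all rows are high and $D$ has an entry $p-1$. Indeed, the matrix of exponents then has all line sums equal to $p-2$ and has a zero entry. So it is a sum of permutation matrices in exactly one way, and the coefficient is a multinomial coefficient up to sign.
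\end{remark}

We say that a $\Gamma$-equivariant connection of rank 3 over $W$ is of \emph{type} $(\chi_1,\chi_2)$ if it is given with a horizontal $\Gamma$-stable flag, whose graded pieces are trivial connections, such that the two successive extension classes generate $H_{\chi_1}$ and $H_{\chi_2}$.

\begin{lemma}\label{step}
Let $\chi_1,\chi_2,\chi_3\in G$ have non-zero coordinates and sum zero, and suppose that at most one of them is holomorphic. If $\cL$ is of type $(\chi_1,\chi_2)$, then $F^*\cL[1/p]$ contains a $\Gamma$-stable lattice of type $(p\chi_1,p\chi_2)$. If neither $\chi_1$ nor $\chi_2$ is holomorphic, then $F^*\cL$ is such a lattice.
\end{lemma}

\begin{proof}
The last statement follows from $\phi H_{\chi_i}=H_{p\chi_i}$. Suppose that $\chi_j$ is holomorphic, with $j=1$ or $2$, and let $\cS\subset\cL$ be the step of rank $j$ in the flag. Since $\chi_1+\chi_2=-\chi_3$ is also holomorphic, we have $H^1(\cO)_{\chi_j}=H^1(\cO)_{\chi_1+\chi_2}=0$. The obstructions to splitting $\cS\subset\cL$ as equivariant $\cO$-modules lie in these two groups, so there is an equivariant projection $\cL\to\cS$. Modulo $p$, the crystal $F^*\cL$ is the Frobenius pull-back of the bundle $\cL/p$ with its canonical connection. So the projection induces a horizontal surjection $F^*\cL\to F^*\cS/p$. Passing to its kernel divides the $j$-th extension class by $p$ and leaves the other one unchanged.
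\end{proof}

\begin{proposition}\label{criterion}
If $G$ has a square which is good at some prime, then $C_G$ is not Ceresa torsion.
\end{proposition}

\begin{proof}
We may assume that the rows generate $G$, so that $p\nmid m$. The rows are distinct. In case (a), the two low rows differ because $p$ is odd, and the remaining row is high because one column has sum $2p-1$. In case (b), two equal rows would make the coefficient vanish, as $p-2$ is odd. So the genus is at least 3. Suppose that $C_G$ is Ceresa torsion. There is no holomorphic form with character $\chi_1+\chi_2=-\chi_3$, so the forms $\kappa$ below are zero.

\emph{Case} (a). We may assume that the first two rows are low and $D_{11}+D_{21}=p$. Put $\alpha_i:=M_{i1}$. Apply Corollary \ref{cor} to $\omega_{\chi_1'}$ and $\omega_{\chi_2'}$ on the formal disc at $b$, with a root $z$ of $x$ as parameter and $\psi^*z=z^p$. We have $\eta_i=c_ix^{\alpha_i}(1+\cdots)\,dx/x$ with $c_i\in W^\times$. The form $\psi^*\omega_{\chi_i'}$ starts with $x^{\alpha_i+D_{i1}}dx/x$, and $D_{i1}>0$. So (\ref{gauge}) gives
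$$
g_i=-\frac{c_i}{\alpha_i}x^{\alpha_i}+\cdots,\qquad h=\frac{c_1c_2}{\alpha_2(\alpha_1+\alpha_2)}x^{\alpha_1+\alpha_2}+\cdots .
$$
Since $\alpha_1+\alpha_2\equiv0\pmod p$, the function $h$ is not integral. This is a contradiction.

\emph{Case} (b). Let $r\geq1$ be minimal such that at least two of the $p^{-r}\chi_i$ are holomorphic. Then $r\geq2$, and we may assume that these have $i=1,2$. Put $\omega_i:=\omega_{p^{-r}\chi_i}$. Lemma \ref{divided}, followed by $r-1$ applications of Lemma \ref{step}, gives a lattice $\cL$ of type $(\chi_1,\chi_2)$ in $F^{r*}\cE(\omega_1,\omega_2;0)[1/p]$. Since no $\chi_i'$ is holomorphic, the last step is a plain Frobenius pull-back.

The stabilizer of $b$ acts on the three basis vectors at $b$ by distinct characters, because $\chi_1$, $\chi_2$ and $\chi_1+\chi_2$ have non-zero first coordinates. So the fiber of $\cL$ is spanned by multiples of these vectors, and Lemma \ref{integral} gives $\cL\simeq\cE(\omega_{\chi_1},\omega_{\chi_2};0)$. Modulo $p$ this connection is therefore a Frobenius pull-back, and it has a basis of horizontal rational sections. Hence there is a rational function $g$ on the special fiber such that $dg=\omega_{\chi_2}$ and $g\,\omega_{\chi_1}$ is exact.

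Now $\omega_{\chi_i}=(\omega_{\chi_i'}/dx)^pQ_i\,dx$, where $\omega_{\chi_i'}$ is defined by the same formula as before and
$$
Q_i:=x^{p-1-D_{i1}}(1-x)^{p-1-D_{i2}}
$$
has degree at most $p-2$. In particular $\omega_{\chi_1}$ is exact, and $g$ differs from $(\omega_{\chi_2'}/dx)^p\int Q_2$ by a $p$-th power. It follows that $(Q_1\int Q_2)\,dx$ is exact. So the coefficient $S(Q_1,Q_2)$ of $x^{p-1}$ in $Q_1\int Q_2$ vanishes.

On polynomials of degree less than $2p-1$, the coefficient of $x^{p-1}$ is invariant under translation. This gives $S((x-s)^{p-2},(x-t)^{p-2})=(s-t)^{p-2}$. For $L_i:=x_{i1}x+x_{i2}(1-x)-x_{i3}$ we deduce that
$$
S(L_1^{p-2},L_2^{p-2})=\pm\det(x_{ij})^{p-2}\big|_{x_{31}=x_{32}=x_{33}=1}.
$$
Comparing coefficients shows that $S(Q_1,Q_2)$ is a unit times the coefficient in (b). This is again a contradiction.
\end{proof}

\section{Magic squares}

In this section the subgroups of $T$ are considered up to permutation of the coordinates. The \emph{width} of $G$ is the least value of $\max k_i-\min k_i$ over the non-constant $(k_1,k_2,k_3)\in\Z^3$ such that $k_1\alpha+k_2\beta+k_3\gamma$ vanishes on $G$. These vectors, with the constant ones, form a lattice of index $|G|$ in $\Z^3/\Z(1,1,1)$. The region $\max k_i-\min k_i<w$ is a hexagon of area $3w^2$. So by Minkowski's theorem the width $w$ satisfies
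\begin{equation}\label{mink}
3w^2\leq4|G| .
\end{equation}
The width is at most 2 exactly when $2\gamma=0$ on $G$ or $\alpha=\beta$ on $G$.

Let $\langle a,b\rangle_N$ be the group generated by $\frac1N(a,b,-a-b)$. For $j\in\Z/w$ put
\begin{align*}
A(w,n,j)&:=\big\langle\tfrac1n(1,-1,0),\ \tfrac1{wn}(j,-j-n,n)\big\rangle,\\
B(w,n,j)&:=\big\langle\tfrac1n(1,1,-2),\ \tfrac1{wn}(j+n,j,-2j-n)\big\rangle .
\end{align*}
These are all the groups of order $wn$ on which $\gamma$ (resp. $\alpha-\beta$) takes $w$ values. In both families, interchanging $\alpha$ and $\beta$ replaces $j$ by $-j-n$, and the group with parameters $(w,tn,tj)$ contains the one with parameters $(w,n,j)$. We call $G$ \emph{exceptional} if it has width at most 2 or is one of $A(3,3,0)$, $A(3,3,1)$, $A(3,4,0)$, $A(3,5,0)$.

\begin{lemma}\label{table}
Each group in the following table has a good square.
\end{lemma}

\begin{center}\footnotesize\setlength{\tabcolsep}{3.5pt}
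\begin{tabular}{lrlr|lrlr|lrlr}
$G$&$m$&rows&$p$&$G$&$m$&rows&$p$&$G$&$m$&rows&$p$\\ \hline
$\langle1,2\rangle_7$&7&1,2; 2,4&3& $A(3,5,2)$&15&2,8; 8,2&$11^*$& $B(3,15,1)$&45&28,13; 14,29&7\\
$\langle1,2\rangle_8$&8&1,2; 2,4&3& $A(3,6,0)$&6&1,3; 3,1&5& $A(6,2,2)$&6&1,4; 4,1&5\\
$\langle1,2\rangle_{10}$&10&3,6; 6,2&3& $A(3,6,1)$&18&1,11; 7,5&17& $A(6,3,0)$&6&2,3; 2,1&5\\
$\langle1,2\rangle_{11}$&11&3,6; 7,3&3& $A(3,7,0)$&21&3,11; 6,8&5& $A(6,3,1)$&18&1,14; 4,2&17\\
$\langle1,3\rangle_{13}$&13&1,3; 3,9&5& $A(3,7,1)$&21&1,13; 13,1&5& $A(6,3,4)$&18&6,3; 8,4&5\\
$\langle1,3\rangle_{14}$&14&1,3; 3,9&3& $A(3,8,0)$&24&9,7; 12,4&5& $A(6,4,0)$&12&3,7; 3,1&11\\
$\langle1,3\rangle_{16}$&16&2,6; 3,9&3& $A(3,9,0)$&9&2,4; 4,2&5& $A(6,4,3)$&24&9,11; 12,4&5\\
$\langle1,3\rangle_{17}$&17&2,6; 7,4&3& $A(3,9,1)$&27&7,11; 16,2&5& $A(6,5,0)$&30&12,13; 12,8&7\\
$\langle1,4\rangle_{19}$&19&2,8; 7,9&3& $A(3,10,0)$&30&6,14; 15,5&7& $A(6,5,3)$&30&15,10; 6,14&7\\
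$\langle2,3\rangle_{19}$&19&1,11; 11,7&3& $B(3,4,0)$&12&7,3; 3,3&$11^*$& $A(9,3,0)$&9&3,2; 3,4&5\\
$A(4,4,0)$&4&1,1; 1,2&3& $B(3,5,0)$&15&8,3; 4,9&7& $A(9,3,1)$&27&11,10; 3,15&5\\
$A(4,4,1)$&16&6,2; 9,3&3& $B(3,5,2)$&15&11,1; 1,11&7& $A(9,3,2)$&27&15,3; 10,2&5\\
$A(4,4,2)$&8&1,5; 2,2&3& $B(3,6,1)$&18&10,4; 5,11&5& $A(9,3,3)$&9&4,1; 1,4&5\\
$A(5,5,0)$&5&1,2; 2,1&3& $B(3,7,0)$&21&10,3; 5,12&5& $A(9,3,7)$&27&14,7; 12,6&5\\
$A(5,5,1)$&25&2,13; 7,8&3& $B(3,7,1)$&21&11,4; 4,11&5& $A(9,4,0)$&36&9,19; 9,15&5\\
$A(5,5,2)$&25&9,6; 12,8&3& $B(3,8,2)$&24&13,5; 2,10&5& $A(9,4,3)$&36&15,13; 9,15&5\\
$B(2,7,1)$&14&10,3; 2,9&3& $B(3,9,0)$&9&4,1; 1,4&5& $A(9,4,6)$&36&12,16; 18,6&5\\
$B(2,8,0)$&8&5,1; 1,5&3& $B(3,9,1)$&27&16,7; 2,11&5& $A(9,5,0)$&45&18,12; 18,7&7\\
$B(2,8,1)$&16&9,1; 1,9&5& $B(3,11,0)$&33&20,9; 10,21&5& $A(9,5,3)$&45&9,21; 21,4&7\\
$A(3,4,1)$&12&1,7; 7,1&5& $B(3,11,2)$&33&19,8; 8,19&5& $A(9,5,6)$&45&27,3; 6,19&7
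\end{tabular}
\end{center}

\begin{proof}
The table gives the upper left $2\times2$ block of $mM$, which determines $M$. In each unstarred entry, either the first two rows satisfy (a) or Remark \ref{entry} applies. For example, in the last entry $45M$ has the rows $(27,3,15)$, $(6,19,20)$, $(12,23,10)$, and $D$ has the rows $(5,6,2)$, $(5,3,5)$, $(3,4,6)$. In the two starred entries all rows are high, and the coefficients in (b) are $\pm9!(\frac1{24}-\frac1{72})$ and $\pm9!(\frac1{48}-\frac1{240})$. Both are prime to 11.
\end{proof}

\begin{lemma}\label{select}
Let $P_1,P_2,P_3\subset\Q$ be cosets of $s\Z$, where $s>0$, with $1\in P_1+P_2+P_3$. Let $(a_i,b_i)$ be intervals of length greater than $s$, with $\sum a_i+2s<1<\sum b_i-2s$. Then there are elements of $P_i\cap(a_i,b_i)$, $i=1,2,3$, with sum 1.
\end{lemma}

\begin{proof}
The three smallest elements have sum less than $1+s$, and so at most 1. Similarly the three largest have sum at least 1. Pass from the first choice to the second one step at a time.
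\end{proof}

\begin{lemma}\label{prime3}
If $G$ has order $N$ prime to 3 and width $w\geq3$, then it has a good square.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the affine lattice of those vectors in $\Q^3$ with coordinate sum 1 which represent elements of $G$. For $p=3$, its nine classes modulo 3 correspond to the nine possible rows of $D$. If $D$ has distinct rows, then there are four possibilities for the set of rows, up to a permutation of the columns. The set $\{(2,0,0),(1,1,0),(2,1,2)\}$ and the set of permutations of $(1,2,2)$ are good. The other two are the permutations of $(2,0,0)$ and those of $(1,1,0)$, and they are disjoint. So it suffices to find two squares, each with distinct rows modulo 3, whose sets of rows modulo 3 are different but not disjoint.

We may assume that the width is attained at $(0,c,w)$, with $0\leq c\leq w/2$. By minimality, $y:=c\beta+w\gamma$ maps $\Lambda$ onto $\Z$. On each level of $y$, the coordinate $\beta$ runs through a coset of $s\Z$, where $s:=w/N$. For $0<y<w$, a point of that level has positive coordinates exactly when
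$$
0<\beta<\lambda(y):=\min\Big\{\frac{w-y}{w-c},\frac yc\Big\},
$$
with $y/0=\infty$. Three such points form a square when their levels add up to $c+w$ and their values of $\beta$ add up to 1. If $c=0$ then $w|N$, so in any case $c+w\geq4$. Note that $\lambda(y)\geq\frac12$ when $c\leq2y\leq c+w$. Note also that three levels which are at least $c$, with sum $c+w$, have $\sum\lambda=(2w-c)/(w-c)\geq2$. Suppose for the moment that $s<\frac14$.

Assume first that $c+w=3y$. On the levels $y-1,y,y+1$ we have $\lambda\geq\frac12$ and $\sum\lambda\geq2$; if $c=y$, the latter holds because $\lambda(y)=1$. Lemma \ref{select}, applied to the intervals $(s,\lambda(y-1))$, $(0,\lambda(y)-s)$, $(0,\lambda(y+1))$, gives a square. Changing the first two values of $\beta$ by $-s$ and $s$ gives a second square, as required.

Otherwise $c+w=2y+y'$ with $y'=y\pm1$. Then $y,y'\geq c$, so $2\lambda(y)+\lambda(y')\geq2$, and $\lambda(y')\geq\frac12$. If $\lambda(y)>3s$, then the interval
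$$
\max\{s,\tfrac12(1-\lambda(y'))\}<\beta<\min\{\lambda(y)-s,\tfrac12\}
$$
has length greater than $s$, and so contains a point $\beta$ of level $y$. The value $\beta':=1-2\beta$, and one of $\beta'\pm s$, give points of level $y'$ with positive coordinates. The squares $(\beta-s,\beta+s,\beta')$ and $(\beta,\beta\mp s,\beta'\pm s)$, on the levels $y,y,y'$, are as required.

We have $\lambda(y)\geq\frac23$ if $c\geq1$, and $\lambda(y)\geq(2w-1)/(3w)$ if $c=0$. By (\ref{mink}) and $3\nmid N$, both $s<\frac14$ and $\lambda(y)>3s$ hold when $w\geq6$. For $(w,c)=(3,1)$, $(4,0)$, $(4,1)$, $(5,0)$, $(5,2)$ the values of $\lambda(y)$ are $1,\frac34,\frac23,\frac35,1$. So the cases which remain are $(w,c,N)=(4,1,17)$ and $(5,0,25)$, and those with $3w^2/4\leq N\leq4w$, namely
$$
w=3,\ N=7,8,10,11;\qquad w=4,\ N=13,14,16;\qquad w=5,\ N=19,20 .
$$
For $N=20$, a subgroup of index 2 has order 10 and width at least 3, and we pass to it. Finally, $G=\langle c,w-c\rangle_N$ if $c$ is prime to $w$; $G=A(w,N/w,j)$ if $c=0$; and $G=B(2,N/2,j)$ if $(w,c)=(4,2)$. All the remaining groups are therefore covered by Lemma \ref{table}.
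\end{proof}

\begin{lemma}\label{famA}
The group $A(3,n,j)$ has a good square unless $n\leq3$, or $n\in\{4,5\}$ and $j\in\{0,-n\}$.
\end{lemma}

\begin{proof}
For $n\leq10$, use Lemma \ref{table} and the inclusions $A(3,8,2)\supset A(3,4,1)$ and $A(3,10,1)\supset A(3,5,2)$. For $n\geq11$, let $p\geq5$ be the least prime which does not divide $n$. Then $n>2p$. This is clear for $p=5,7$, and follows from Bertrand's postulate for larger $p$.

We use the rows $(\alpha,\frac23-\alpha,\frac13)$, with $\alpha\in\frac j{3n}+\frac1n\Z$ and $0<\alpha<\frac23$. Lemma \ref{select} with $s=p/n$ gives a square for which the first column of $D$ is $(\frac{p-1}2,\frac{p+1}2,p-1)$. If $p\equiv1\pmod3$, then the entries of the last column are $\frac{p-1}3$, the first two rows are low, and (a) holds. If $p\equiv2\pmod 3$, then these entries are $\frac{2p-1}3$, all rows are high, and Remark \ref{entry} applies.
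\end{proof}

\begin{lemma}\label{famB}
The group $B(3,n,j)$ is exceptional or has a good square.
\end{lemma}

\begin{proof}
Suppose that $n\geq13$ and $5\nmid n$, and take $p=5$. Consider the rows with $\alpha-\beta=\pm\frac13$. For each sign, $\gamma$ runs through a coset of $\frac2n\Z$, so it takes three consecutive values in $(0,\frac12)$. Any two of these rows with opposite signs extend to a square. For the positive sign the row of $D$ is one of
$$
(1,3,0),\quad(3,0,1),\quad(0,2,2),\quad(2,4,3),\quad(4,1,4),
$$
and for the negative sign the first two entries are interchanged. One checks that the square is good if the last entries of the two rows form, in either order, one of the pairs
$$
(0,4),\quad(1,2),\quad(1,3),\quad(1,4),\quad(3,3),\quad(4,4).
$$
Any three residues have together at least three partners in this list. Three of the five residues are available for each sign, so a good pair exists.

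For $n\leq3$ and for $(n,j)=(4,1)$ the group is exceptional. If $t|n$, and $3\nmid t$ or $j=0$, then $B(3,n,j)$ contains $B(3,n/t,j')$ for a suitable $j'$, with $j'=0$ if $j=0$. This reduces all the other cases to the one just treated, to $B(3,6,0)=A(3,6,0)$, or to the groups $B(3,n,j)$ in Lemma \ref{table}. For instance, if $5|n$ we pass to $n=5$, to $n=15$ or to the 3-part of $n$, according as $v_3(n)$ is 0, 1 or larger.
\end{proof}

\begin{proposition}\label{all}
Every finite subgroup of $T$ is exceptional or has a good square.
\end{proposition}

\begin{proof}
Let $G$ be a counterexample of least order. By Lemma \ref{prime3}, it has a subgroup of index 3, and this subgroup is exceptional. If $\alpha=\beta$ on the subgroup, then $G=B(3,n,j)$. If $2\gamma=0$ on it, then $G=A(3,n,j)$ or $A(6,n,j)$. In the other four cases, $G=A(3,n,j)$, or $G=A(9,n,j)$ with $3\leq n\leq5$. Groups of order at most 6 are exceptional by (\ref{mink}), so Lemmas \ref{famA} and \ref{famB} exclude $A(3,n,j)$ and $B(3,n,j)$.

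The groups $A(6,n,j)$ and $A(9,n,j)$ contain $A(3,n,j)$. By Lemma \ref{famA} and the symmetry $j\mapsto-j-n$, we may assume that $n\in\{2,3\}$, or that $n\in\{4,5\}$ and $3|j$. The groups $A(6,2,0)$ and $A(6,2,5)$ have width 2, and $A(6,2,1)=B(3,4,0)$. Up to the same symmetry, all the others appear in Lemma \ref{table}.
\end{proof}

\begin{theorem}\label{main}
Let $C$ be an abelian cover of $\mathbb{P}^1_\C$ branched at three points, of genus at least 3. The following are equivalent:

(i) the Ceresa cycle of $C$ is torsion modulo algebraic equivalence;

(ii) for some divisor $b$ of degree one, $Z_b$ is torsion modulo rational equivalence;

(iii) $C$ is hyperelliptic, or is one of $y^3=x^4+x$, $y^3=x^4+1$, $y^3=x^5+1$.
\end{theorem}

\begin{proof}
Write $C=C_G$. If (i) holds, then $G$ is exceptional by Propositions \ref{criterion} and \ref{all}. If $2\gamma=0$ on $G$, then $C$ is a double cover of the rational curve attached to $\ker\gamma$. If $\alpha=\beta$ on $G$, then $C$ has the form $y^n=x(1-x)$. In both cases $C$ is hyperelliptic. The group $A(3,3,0)$ gives a curve of genus 1, and the other three groups give the curves (\ref{three}) \cite[\S 3.2]{LiS}. So (i) implies (iii).

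Clearly (ii) implies (i), and (ii) holds for a hyperelliptic curve if $b$ is a Weierstrass point. By criterion (A) of \cite{LaS}, (ii) also holds whenever $\Lambda^3H^1(C)$ has no invariants under $\mathrm{Aut}(C)$. For the curves (\ref{three}), an invariant would give three distinct elements of $G$ with non-zero coordinates and sum zero. After a change of sign, they would all have $\gamma=\frac13$. The possible values of $\alpha$ are then $\{\frac19,\frac49,\frac79\}$, $\{\frac14,\frac24,\frac34\}$ and $\{\frac15,\frac25,\frac35,\frac45\}$ respectively, and no three distinct values have an integral sum.
\end{proof}

\begin{remark}
The conclusions extend to covers. If a curve dominates a non-hyperelliptic $C_G$ of genus at least 3 other than the curves (\ref{three}), or a curve as in Proposition \ref{superprop}, then its Ceresa cycle has infinite order modulo algebraic equivalence.
\end{remark}

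\end{document}
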